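# The Ten Martini Problem for every analytic potential, outside a countable set of couplings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\alpha$ be any irrational number and $v$ any nonconstant real-analytic function on the circle. We prove that the Schrödinger operator with potential $\lambda v(x+n\alpha)$ has Cantor spectrum for all but countably many $\lambda\in\mathbb R$. We also show that the exceptional set can be infinite. The part of the spectrum with positive Lyapunov exponent was recently treated by Ge, Jitomirskaya and You. Our contribution is the part where the exponent vanishes.

## 1. Introduction

Fix an irrational $\alpha$ and let $\mathbb T=\mathbb R/\mathbb Z$. For $v\in C^\omega(\mathbb T,\mathbb R)$ consider
$$(H_{v,x}u)_n=u_{n+1}+u_{n-1}+v(x+n\alpha)u_n\qquad\text{on }\ell^2(\mathbb Z).$$
Let $\Sigma(v)$ be the spectrum, $N$ the integrated density of states and $L$ the Lyapunov exponent. Put
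$$Z(v)=\{E\in\mathbb R: L(E)=0\}\subset\Sigma(v).$$
The Ten Martini Problem for $v$ asks whether $\Sigma(v)$ is a Cantor set.

### Previous results

For $v=2\lambda\cos2\pi x$, $\lambda\ne0$, the problem was solved by Avila and Jitomirskaya [AJ09], after work of Choi–Elliott–Yui [CEY], Puig [P04] and others. Han [H] proved that all gaps are open for the non-self-dual extended Harper's model at Diophantine frequencies. For general analytic $v$, the best results known to us are the following.

* **Positive exponent.** Ge, Jitomirskaya and You [GJY2] proved, for every irrational $\alpha$, that $\Sigma(v)$ contains no interval on which $L>0$. Goldstein–Schlag [GS] had proved this for almost every $\alpha$, and Han–Schlag–Yang [HSY] give another proof for Diophantine $\alpha$. By [SS], it follows that $\Sigma(\lambda v)$ is a Cantor set when $v$ is nonconstant and $|\lambda|$ is large.
* **Type I operators.** The spectrum is a Cantor set for Type I operators, a class that includes perturbations of the cosine [GJY1]. For the opening of all gaps in this class, see [LXZ, Ge26].
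* **Generic small potentials.** For Diophantine $\alpha$, a Baire generic small analytic potential has Cantor spectrum [E, P06]. This method perturbs arbitrarily high Fourier modes. It gives no information about the multiples of a given $v$.
* **Counterexamples.** As reported in [GJY2], Argentieri and Avila have announced small analytic potentials whose spectra contain intervals.

So Cantor spectrum can fail where $L=0$. For a general given $v$, these results leave open whether it fails on a whole interval of couplings.

### New results

**Theorem 1.** *Let $\alpha$ be irrational and let $v,w\in C^\omega(\mathbb T,\mathbb R)$, with $v$ nonconstant. For all but countably many $\lambda\in\mathbb R$:*

*(a) $Z(w+\lambda v)$ has empty interior;*

*(b) $\Sigma(w+\lambda v)$ is a Cantor set.*

There is no arithmetic condition on $\alpha$, and no smallness, genericity or Type I condition on the potential.

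Theorem 1 follows from a rigidity statement. An *analytic family* is a real-analytic function $(s,x)\mapsto v_s(x)\in\mathbb R$ on $S\times\mathbb T$, where $S$ is an open interval.

**Theorem 2.** *For every irrational $\alpha$ and every analytic family, exactly one of the following holds.*

1. *$Z(v_s)$ has empty interior for all but countably many $s\in S$.*
2. *There are locally Lipschitz functions $a<b$ on $S$ such that $[a(s),b(s)]\subset Z(v_s)$ for every $s\in S$, and $N_{v_s}(a(s))$ and $N_{v_s}(b(s))$ do not depend on $s$.*

In Theorem 1, "countably many" cannot be replaced by "finitely many".

**Theorem 3.** *Suppose $\operatorname{dist}(k\alpha,\mathbb Z)\ge\gamma|k|^{-\tau}$ for all $k\neq0$, where $\gamma>0$ and $\tau\ge1$. Then there is a nonconstant $v\in C^\omega(\mathbb T,\mathbb R)$ such that $\Sigma(\lambda v)$ contains an interval for infinitely many $\lambda>0$.*

We do not decide whether a nonconstant trigonometric polynomial can have a nonzero exceptional coupling.

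### Method

We start from the strategy of [H], which goes back to [MP, P04, AJ10]. At a subcritical energy singled out by its rotation number, one uses almost reducibility to bring the cocycle to a normal form. One then averages a perturbation to first order. In [H] the energy is perturbed, and Aubry duality supplies the nondegeneracy that opens a gap.

For general $v$ that nondegeneracy can fail. We apply the strategy instead at an *endpoint of a hypothetical interval*, and we perturb the *parameter*. This shows that the density of states at the endpoint cannot change. The interval then survives to large coupling, where $L>0$.

Two further ingredients are needed. Endpoints of intervals in $Z(v)$ are never critical (§4), and intervals present for an accumulating set of parameters are present for an open set (§5). Both use the analytic continuation of the Weyl function through an interval, an idea taken from [AJ09], and both are variants of Hartogs' lemma.

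The preprint [GJY2] is used only to pass from $Z(v)$ to $\Sigma(v)$. Theorems 1(a), 2 and 3 do not depend on it.

## 2. Notation and quoted results

Write $e(x)=e^{2\pi ix}$. Let $\mathbb H$ be the upper half-plane and $R_\varphi$ the rotation by angle $2\pi\varphi$. Matrices act on the Riemann sphere by Möbius maps. Put
$$T(a)=\begin{pmatrix}a&-1\\1&0\end{pmatrix},\qquad A_E(x)=T(E-v(x)).$$
Let $L(E,y)$ be the Lyapunov exponent of $A_E(\cdot+iy)$ over $x\mapsto x+\alpha$, so that $L(E)=L(E,0)$. An energy $E\in Z(v)$ is *subcritical* if $L(E,y)=0$ for all small $|y|$.

**(A) Basic facts** (see [D]). The set $\Sigma(v)$ is compact, has no isolated points and is the support of $dN$. The function $N$ is jointly continuous in $E$ and $v\in C(\mathbb T,\mathbb R)$. We have $N=1-2\rho$, where $\rho\in[0,\frac12]$ is the fibered rotation number of $A_E$.

The rotation number is defined modulo $1$ for continuous $SL(2,\mathbb R)$ cocycles homotopic to a constant. It is invariant under conjugacies homotopic to a constant. Directly from its definition, if $\varphi\in C(\mathbb T,\mathbb R)$ and $A$ is close to $R_{\varphi(\cdot)}$, then
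$$\operatorname{dist}\Big(\rho(A)-\int\varphi,\ \mathbb Z\Big)\le C\|A-R_\varphi\|_\infty. \tag{1}$$

**(B) Kotani theory** [K, S]. If $L=0$ on an interval $J$, then $H_{v,x}$ is reflectionless on $J$ for almost every $x$. In terms of the function $M$ defined in §3, this says that $M(E+i0,x)=M(E-i0,x)$ for almost every $E\in J$.

**(C) Continuity and global theory** [BJ, A15]. The function $L(E)$ is continuous. For real $E$, the function $y\mapsto L(E,y)$ is even, convex and piecewise affine, with slopes in $2\pi\mathbb Z$. Suppose $L(E_0,y_1)>0$ and $L(E_0,\cdot)$ is affine near $y_1$. Then $A_{E_0}(\cdot+iy_1)$ is uniformly hyperbolic, and $L(E,y)$ is real-analytic near $(E_0,y_1)$.

**(D) Subcritical cocycles.** Let $DC_\alpha$ be the set of $\rho$ such that, for some $\gamma,\tau>0$,
$$\operatorname{dist}(2\rho-k\alpha,\mathbb Z)\ge\gamma(1+|k|)^{-\tau}\quad\text{for all }k\in\mathbb Z.$$
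This set has full measure. For every irrational $\alpha$, if $E$ is subcritical and $\rho(E)\in DC_\alpha$, then there is a real-analytic $B:\mathbb T\to PSL(2,\mathbb R)$ such that $B(x+\alpha)^{-1}A_E(x)B(x)$ is a rotation for every $x$.

Statement (D) combines two theorems. By Avila's almost reducibility theorem ([A10, A23]; see also [Ge24]), a subcritical cocycle can be conjugated arbitrarily close to a constant on a fixed strip. Such conjugacies preserve the condition $\rho\in DC_\alpha$. By Hou–You [HY] and You–Zhou [YZ], a cocycle close to a constant with $\rho\in DC_\alpha$ is analytically conjugate to rotations, and the required closeness does not depend on $\gamma,\tau$. See also [AFK].

**(E) Positive exponent** [GJY2, Theorem 1.1]. For irrational $\alpha$ and analytic $v$, the set $\Sigma(v)$ contains no interval on which $L>0$.

We also use an elementary observation. Let $E$ be real, and suppose a continuous $m:\mathbb T\to\mathbb H$ solves
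$$m(x+\alpha)+\frac1{m(x)}=E-v(x), \tag{2}$$
which is the equation $A_E(x)\cdot m(x)=m(x+\alpha)$. Put
$$B=(\operatorname{Im}m)^{-1/2}\begin{pmatrix}\operatorname{Im}m&\operatorname{Re}m\\0&1\end{pmatrix},\qquad \varphi=\frac{\arg m}{2\pi}\in(0,\tfrac12).$$
Applying the matrices to the vector $(i,1)^{\mathsf T}$ shows that
$$B(x+\alpha)^{-1}A_E(x)B(x)=R_{\varphi(x)}. \tag{3}$$
Hence $L(E)=0$ and $\rho(E)=\int\varphi$. In the situation of (D), the image of $i$ under the conjugacy is a real-analytic solution of (2).

## 3. The invariant section

**Lemma 4.** *For each $\Lambda>0$ there is $c_0=c_0(\Lambda)>0$ with the following property. Let $|a|,|a'|\le\Lambda$ and $\eta>0$. Let $G,G'\in SL(2,\mathbb C)$ be within $c_0\eta$ of $T(a),T(a')$ respectively. Consider the compact set*
$$K_\eta=\{z:\operatorname{Im}z\ge c_0\eta(1+|z|^2)\}\subset\mathbb H.$$
*If $\operatorname{Im}a,\operatorname{Im}a'\ge\eta$, then $G'G$ maps $\mathbb H$ into $K_\eta$. If $\operatorname{Im}a,\operatorname{Im}a'\le-\eta$, then $(G'G)^{-1}$ does.*

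*Proof.* Let $Q(u)=\operatorname{Im}(u_1\bar u_2)$ for $u\in\mathbb C^2$. Then
$$Q(T(a')T(a)u)-Q(u)=\operatorname{Im}a\,|u_1|^2+\operatorname{Im}a'\,|au_1-u_2|^2 .$$
In the first case this is at least $2c\eta|u|^2$, with $c=c(\Lambda)>0$. For small $c_0$ we get $Q(G'Gu)\ge Q(u)+c\eta|u|^2$. Since $|G'Gu|\le C(\Lambda)|u|$, the claim follows after decreasing $c_0$. In the second case we get in the same way $Q(u)\ge Q(G'Gu)+c\eta|u|^2$. ∎

By the Schwarz lemma, Möbius maps sending $\mathbb H$ into a fixed compact subset of $\mathbb H$ contract the hyperbolic metric uniformly. So the limits
$$M(E,x)=\begin{cases}\lim_n A_E(x-\alpha)\cdots A_E(x-n\alpha)\cdot z_0,&\operatorname{Im}E>0,\\[2pt] \lim_n A_E(x)^{-1}\cdots A_E(x+(n-1)\alpha)^{-1}\cdot z_0,&\operatorname{Im}E<0\end{cases} \tag{4}$$
exist uniformly in $z_0\in\mathbb H$ and do not depend on $z_0$.

The function $M$ takes values in $\mathbb H$, is holomorphic in $E$ and continuous in $x$, and solves (2). It equals $u_0/u_{-1}$ for the solution of $H_{v,x}u=Eu$ that decays at $-\infty$ if $\operatorname{Im}E>0$, and at $+\infty$ if $\operatorname{Im}E<0$. Define its Cayley transform
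$$f=\frac{M-i}{M+i},\qquad |f|<1 .$$

The next lemma is essentially contained in [AJ09].

**Lemma 5.** *Let $D$ be an open disc centered on $\mathbb R$. Then $D\cap\mathbb R\subset Z(v)$ if and only if $f(\cdot,x)$ extends holomorphically to $D$ for every $x\in\mathbb T$. In that case the extension is continuous on $D\times\mathbb T$, it satisfies $|f|<1$, and the corresponding $M$ solves (2).*

*Proof.* Suppose the extension exists for a dense set of $x$. The extensions are bounded by $1$, and $f$ is continuous in $x$ for nonreal $E$. By Vitali's theorem the extension exists for every $x$ and is jointly continuous. The maximum principle gives $|f|<1$, and (2) persists by continuity. By (3), $L=0$ on $D\cap\mathbb R$.

Conversely, suppose $L=0$ on $D\cap\mathbb R$. Since $f$ is bounded, (B) and Morera's theorem give the extension for almost every $x$. ∎

## 4. Intervals do not end at critical energies

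**Proposition 6.** *If $a<b$ and $(a,b)\subset Z(v)$, then $a$ and $b$ are subcritical.*

*Proof.* We treat $b$; the argument for $a$ is the same. Let $D$ be the disc with diameter $(a,b)$.

*Step 1: a lower bound for the width of analyticity.* Choose $c>0$ so that, for nonreal $E\in\overline D$, the function $v$ is holomorphic on the strip $|\operatorname{Im}x|<c|\operatorname{Im}E|$ and satisfies $|\operatorname{Im}v|\le\frac12|\operatorname{Im}E|$ there. By Lemma 4, formula (4) extends $f(E,\cdot)$ holomorphically to this strip, with $|f|<1$.

The Fourier coefficients $f_k(E)$ of $f(E,\cdot)$ are holomorphic on $D$ by Lemma 5. Shifting the contour gives
$$\log|f_k(E)|\le-2\pi c\,|k|\,|\operatorname{Im}E|,\qquad E\in D.$$
Since $\log|f_k|$ is subharmonic, it is bounded by the Poisson integral of the right side. For $E\in(a,b)$ this gives $|f_k(E)|\le e^{-2\pi|k|h(E)}$, where
$$h(E)=\frac{c}{\pi(b-a)}\int_{\partial D}\frac{(b-E)(E-a)}{|\zeta-E|^2}\,|\operatorname{Im}\zeta|\,|d\zeta| .$$
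So $f(E,\cdot)$, like $v$, extends holomorphically to $|\operatorname{Im}x|<h(E)$. The integral $\int_{\partial D}|\operatorname{Im}\zeta|\,|\zeta-b|^{-2}|d\zeta|$ diverges. By Fatou's lemma,
$$\frac{h(E)}{b-E}\to\infty\qquad\text{as }E\uparrow b. \tag{5}$$

*Step 2: $L(E,y)=0$ for $E\in(a,b)$ and $|y|<h(E)$.* The vector $U=(i(1+f),\,1-f)^{\mathsf T}$ is holomorphic and nowhere zero on the strip $|\operatorname{Im}x|<h(E)$. By (2) and analytic continuation,
$$A_E(x)U(x)=\ell(x)U(x+\alpha),$$
where $\ell$ is holomorphic, periodic and nowhere zero.

For real $x$ we have $\ell(x)=i(1+f(x))/(1-f(x+\alpha))$. This has winding number zero because $|f|<1$. Thus $\ell$ has a periodic holomorphic logarithm, and $\int_{\mathbb T}\log|\ell(x+iy)|\,dx$ does not depend on $y$.

In a continuous unitary frame with first vector $U/|U|$, the cocycle is triangular. So $L(E,y)$ is the absolute value of this integral, and $L(E,y)=L(E,0)=0$.

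*Step 3: conclusion.* By continuity, $L(b)=0$. Suppose $b$ is not subcritical. By (C), $L(b,y)=2\pi\omega y$ on some interval $[0,2y_1]$, with $\omega\ge1$, and $L$ is real-analytic near $(b,y_1)$. For $E$ near $b$ and $0\le y\le y_1$, convexity gives
$$L(E,y)\ge L(E,y_1)+(y-y_1)\,\partial_yL(E,y_1)\ge2\pi\omega y-C|E-b| .$$
So $L(E,y)>0$ at $y=C(b-E)$ when $E<b$ is close to $b$. This contradicts Step 2 and (5). ∎

## 5. Propagation in the parameter

**Lemma 7.** *Let $R,\kappa>0$, $D=\{|z|<R\}$ and $I=(-R/\kappa,R/\kappa)$. Let $F$, with $|F|\le1$, be defined on the union of*
$$W=\{(z,t)\in D\times\mathbb C:\kappa|t|<|\operatorname{Im}z|\}\quad\text{and}\quad(D\setminus\mathbb R)\times I .$$
*Assume that $F$ is holomorphic on $W$, and that $F(\cdot,t)$ is holomorphic on $D\setminus\mathbb R$ for each $t\in I$. Suppose $F(\cdot,t_j)$ extends holomorphically to $D$ for a sequence of nonzero real $t_j\to0$.*

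*Then $F(\cdot,t)$ extends holomorphically to $\{|z|<R/2\}$ for every real $t$ with $4\kappa|t|<R$.*

*Proof.* Suppose first that $g$ is holomorphic on $D$ and $|g|\le\Gamma|\operatorname{Im}z|^{-n}$. We claim that
$$|g(z)|\le\Gamma\,(2R)^n\,|R^2-z^2|^{-n}. \tag{6}$$
Indeed, $|r^2-z^2|=2r|\operatorname{Im}z|$ on the circle $|z|=r$. Apply the maximum principle to $(r^2-z^2)^ng$ and let $r\uparrow R$.

On $W$ write $F=\sum_n c_n(z)t^n$. The $c_n$ are holomorphic on $D\setminus\mathbb R$. With $\theta=2\kappa/|\operatorname{Im}z|$, Cauchy's estimate gives $|c_n|\le(\theta/2)^n$.

We show by induction on $n\ge0$ that $c_n$ extends holomorphically to $D$. If $c_0,\dots,c_{n-1}$ extend, so does
$$g_j=t_j^{-n}\Big(F(\cdot,t_j)-\sum_{l<n}c_lt_j^l\Big).$$
Where $\theta|t_j|\le1$, summing the tail of the series gives $|g_j|\le2\theta^n$. Where $\theta|t_j|>1$, the bound $|F|\le 1$ gives
$$|g_j|\le\theta^n+\sum_{l<n}(\theta/2)^l\theta^{n-l}\le3\theta^n .$$
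By (6), the $g_j$ are locally bounded on $D$, uniformly in $j$. They converge to $c_n$ off the real axis. By Montel's theorem, $c_n$ extends.

Now (6) gives $|c_n|\le(8\kappa/3R)^n$ on $|z|<R/2$. For real $t$ with $4\kappa|t|<R$, the series therefore converges uniformly on that disc. Its sum equals $F(z,t)$ where $|\operatorname{Im}z|>R/4$, and hence on both open half-discs. ∎

Now fix an analytic family. For $p=(E,s)$ write $A_p(x)=T(E-v_s(x))$, and similarly $L(p)$, $\rho(p)$ and $M(p,x)$. Define
$$\mathcal U=\text{the interior in }\mathbb R\times S\text{ of }\{p:L(p)=0\},\qquad \mathcal U_s=\{E:(E,s)\in\mathcal U\}.$$

A *chart* at $(E_0,s_0)\in\mathbb R\times S$ consists of $\sigma\in\mathbb R$ and $Y\in C(\mathbb T,\mathfrak{sl}(2,\mathbb R))$. Given a chart, put
$$p(z,t)=(E_0+z+\sigma t,\ s_0+t),\qquad \tilde A(z,t,x)=e^{-tY(x+\alpha)}A_{p(z,t)}(x)\,e^{tY(x)} .$$
We say that the chart has *constants* $(\Lambda,\delta,\varepsilon)$, all positive, if $(s_0-\delta,s_0+\delta)\subset S$, the family extends holomorphically to $|s-s_0|<\delta$, and
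$$|E_0+z+\sigma t-v_{s_0+t}(x)|\le\Lambda,\qquad\|e^{tY(x)}\|\le2,\qquad\|\partial_t\tilde A(z,t,x)\|\le\varepsilon$$
for all complex $|z|,|t|<\delta$ and all $x\in\mathbb T$.

**Proposition 8.** *Take a chart with constants $(\Lambda,\delta,\varepsilon)$, and put $\kappa=4\varepsilon/c_0(\Lambda)$. Let $z_*,t_*\in\mathbb R$ and $R>0$ satisfy*
$$|z_*|+R<\delta,\qquad |t_*|+R/\kappa<\delta.$$
*Put $J=(z_*-R,z_*+R)$.*

*(i) Suppose $L=0$ on $p(J\times\{t_j\})$ for a real sequence $t_j\to t_*$ with $t_j\ne t_*$. Then $p(z_*,t)\in\mathcal U$ for every real $t$ with $4\kappa|t-t_*|<R$.*

*(ii) The same conclusion holds if $p(J\times\{t_*\})\subset\mathcal U$.*

*Proof.* (i) Consider the cocycle
$$\hat A(z,t,x)=e^{t_*Y(x+\alpha)}\tilde A(z,t,x)e^{-t_*Y(x)}.$$
It is within $4\varepsilon|t-t_*|$ of $\hat A(z,t_*,x)=A_{p(z,t_*)}(x)$. The latter matrix is $T(a)$ with $\operatorname{Im}a=\operatorname{Im}z$. So Lemma 4 applies when $\kappa|t-t_*|<|\operatorname{Im}z|$. On that set, formula (4) with $\hat A$ in place of $A_E$ and $n$ even defines an $\mathbb H$-valued function $\hat M(z,t,x)$, holomorphic in $(z,t)$.

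For real $t$ and any nonreal $z$, the same limits exist and equal
$$\hat M(z,t,x)=e^{-(t-t_*)Y(x)}\cdot M(p(z,t),x).$$
This is because $SL(2,\mathbb R)$ preserves $\mathbb H$ and the convergence in (4) is uniform in $z_0$.

Fix $x$ and let $F$ be the Cayley transform of $\hat M$. For real $t$, it differs from $f(p(z,t),x)$ by an automorphism of the unit disc that does not depend on $z$. By Lemma 5, $F(\cdot,t_j)$ extends to $|z-z_*|<R$. By Lemma 7, $F(\cdot,t)$ extends to $|z-z_*|<R/2$ for real $t$ with $4\kappa|t-t_*|<R$.

This holds for every $x$. By Lemma 5 again, $L(p(z,t))=0$ on the open real rectangle $|z-z_*|<R/2$, $4\kappa|t-t_*|<R$. This proves (i).

(ii) Since $\mathcal U$ is open, the hypothesis of (i) holds with any $R'<R$ in place of $R$. ∎

## 6. Averaging at a subcritical energy

Let $q_n$ be the continued fraction denominators of $\alpha$. Define
$$\mathcal G=\{\rho\in DC_\alpha:\ e(2q_n\rho)\not\to1\}.$$
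This set has full measure. Indeed, if $e(2q_n\rho)\to1$ on a bounded measurable set $X$, then $|X|=\lim\int_Xe(2q_n\rho)\,d\rho=0$ by the Riemann–Lebesgue lemma.

**Proposition 9.** *Let $p_0=(E_0,s_0)$. Suppose that $E_0$ is subcritical for $v_{s_0}$ and that $\rho(p_0)\in\mathcal G$. Then there are $\sigma$ and $\Lambda$ such that, for every $\varepsilon>0$, some chart $(\sigma,Y)$ at $p_0$ has constants $(\Lambda,\delta,\varepsilon)$ for some $\delta>0$.*

*Proof.* Write $A=A_{p_0}$ and take $\Lambda=1+\|E_0-v_{s_0}\|_\infty$. It suffices to make $\|\partial_t\tilde A(0,0,\cdot)\|_\infty$ arbitrarily small by the choice of $Y$. We can then choose $\delta$ by continuity.

By (D), equation (2) has a real-analytic solution $m:\mathbb T\to\mathbb H$. Let $B$ and $\varphi$ be as in (3). Put
$$\mathbf n=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad \psi(x)=\sigma-\partial_sv_s(x)|_{s=s_0}.$$
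A direct computation gives
$$\partial_t\tilde A(0,0,x)\,A(x)^{-1}=\psi(x)\mathbf n-Y(x+\alpha)+A(x)Y(x)A(x)^{-1}.$$
Substitute $Y=BXB^{-1}$ and conjugate by $B(x+\alpha)$. The right side becomes
$$\frac{\psi(x)}{\operatorname{Im}m(x+\alpha)}\,\mathbf n-\big[X(x+\alpha)-R_{\varphi(x)}X(x)R_{\varphi(x)}^{-1}\big]. \tag{7}$$
Choose $\sigma$ so that $\int\psi(x)/\operatorname{Im}m(x+\alpha)\,dx=0$.

Split $\mathfrak{sl}(2,\mathbb R)$ into antisymmetric and symmetric matrices. This identifies it with $\mathbb R\oplus\mathbb C$, and conjugation by $R_\varphi$ acts as $(\xi,\zeta)\mapsto(\xi,e(2\varphi)\zeta)$.

The $\mathbb R$-component of the first term of (7) has mean zero. It is thus a uniform limit of trigonometric polynomials of mean zero, and each of these has the form $\xi(x+\alpha)-\xi(x)$.

For the $\mathbb C$-component, it suffices to show that the functions
$$\zeta(x+\alpha)-e(2\varphi(x))\zeta(x),\qquad\zeta\in C(\mathbb T,\mathbb C),$$
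are dense in $C(\mathbb T,\mathbb C)$. If they are not, a nonzero complex measure $\nu$ annihilates them. The translate of $\nu$ by $\alpha$ then equals $e(2\varphi)\nu$, so $|\nu|$ is invariant under that translation. After normalization, $d\nu=g\,dx$ with $|g|=1$, and $g(x-\alpha)=e(2\varphi(x))g(x)$ almost everywhere. Iterating,
$$g(x-\alpha)=e\Big(2\sum_{j=0}^{q_n-1}\varphi(x+j\alpha)\Big)\,g(x-\alpha+q_n\alpha).$$

Now $\sum_{j<q_n}\varphi(x+j\alpha)-q_n\int\varphi\to0$ uniformly. This is clear for trigonometric polynomials. It follows for $\varphi$ by approximation in $C^1$ and the Denjoy–Koksma inequality. Also $g(\cdot+q_n\alpha)\to g$ in $L^2$. Hence $e(2q_n\rho(p_0))\to1$, which contradicts $\rho(p_0)\in\mathcal G$.

So (7) can be made arbitrarily small. ∎

## 7. Proofs of Theorems 1 and 2

### Proof of Theorem 2

The two alternatives exclude each other. Assume that the first fails.

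*Step 1: $\mathcal U$ is nonempty.* Some open interval with rational endpoints lies in $Z(v_s)$ for uncountably many $s$. These parameters accumulate at some $s_0\in S$. Take $E_0$ in that interval. Apply Proposition 8(i) with $\sigma=0$, $Y=0$, $z_*=t_*=0$ and $R$ small. It gives $(E_0,s_0)\in\mathcal U$.

*Step 2: components of $\mathcal U_s$ have Lipschitz endpoints.* Fix a compact interval $S'\subset S$. The sets $Z(v_s)$, $s\in S'$, are uniformly bounded. So the charts $\sigma=0$, $Y=0$ at their points have common constants. By Proposition 8(ii) there are $R_0,K>0$ such that, for $s,s'\in S'$,
$$(E-R,E+R)\subset\mathcal U_s\ \text{ and }\ K|s-s'|<R\le R_0\quad\Longrightarrow\quad E\in\mathcal U_{s'}. \tag{8}$$

Let $(a,b)$ be a component of $\mathcal U_s$. Suppose $\eta=K|s-s'|$ is less than $\min(R_0,(b-a)/4)$. By (8), $(a+\eta,b-\eta)$ lies in a component $(a',b')$ of $\mathcal U_{s'}$. By (8) again, $(a'+\eta,b'-\eta)\subset\mathcal U_s$. This last interval contains the midpoint of $(a,b)$, so it lies in $(a,b)$. Therefore
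$$|a-a'|\le K|s-s'|,\qquad|b-b'|\le K|s-s'|.$$

Now take a component of $\mathcal U_{s_1}$, $s_1\in S'$, with length $l$ and midpoint $E_1$. On the interval
$$I=\{s\in S':\ 20K|s-s_1|<\min(R_0,l)\}, \tag{9}$$
let $(a(s),b(s))$ be the component of $\mathcal U_s$ containing $E_1$. By the preceding paragraph, $a$ and $b$ are well defined and $K$-Lipschitz on $I$.

*Step 3: the function $r(s)=\rho(b(s),s)$ has derivative zero at every interior point $s_0$ of $I$ with $r(s_0)\in\mathcal G$.*

Put $p_0=(b(s_0),s_0)$. By Proposition 6, $b(s_0)$ is subcritical, so Proposition 9 applies. Fix $\varepsilon>0$, take the chart it provides, and put $\kappa=4\varepsilon/c_0(\Lambda)$. Define
$$\beta(t)=b(s_0+t)-b(s_0)-\sigma t.$$
Then $\beta(t)\to0$ as $t\to0$, and $p(\beta(t),t)=(b(s_0+t),s_0+t)\notin\mathcal U$. We claim that
$$|\beta(t)|\le4\kappa|t|\qquad\text{for all small }t. \tag{10}$$
We use Proposition 8(ii) with $R=|\beta(t)|$. Its size conditions hold for small $t$.

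* Suppose $\beta(t)<-4\kappa|t|$. Take $(z_*,t_*)=(\beta(t),0)$. The segment $p(J\times\{0\})$ is $(b(s_0)-2R,b(s_0))\times\{s_0\}$, which lies in $\mathcal U$. Hence $p(\beta(t),t)\in\mathcal U$, which is false.
* Suppose $\beta(t)>4\kappa|t|$. Take $(z_*,t_*)=(0,t)$ and put $s=s_0+t$. The segment $p(J\times\{t\})$ is $(b(s)-2R,b(s))\times\{s\}$, which lies in $\mathcal U$. Hence $p_0\in\mathcal U$, which is false.

This proves (10). It follows that
$$\|\tilde A(\beta(t),t,\cdot)-A_{p_0}\|_\infty\le\varepsilon|t|+|\beta(t)|\le(1+16/c_0)\,\varepsilon|t| .$$

The cocycle $\tilde A(\beta(t),t,\cdot)$ has rotation number $r(s_0+t)$, because $e^{tY}$ is homotopic to the identity. Conjugate it by the matrix $B$ in (3) associated with $p_0$, and apply (1). For small $t$ we get
$$|r(s_0+t)-r(s_0)|\le C\varepsilon|t|.$$
Here $C$ depends only on $B$ and $\Lambda$, and not on $\varepsilon$. So $r'(s_0)=0$.

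*Step 4: $r$ is constant on $I$.* Any real function on an interval maps the set where its derivative exists and vanishes onto a null set; this is the one-dimensional Sard lemma. By Step 3, $r(I)\cap\mathcal G$ is null. Since $\mathcal G$ has full measure, $r(I)$ is null. But $r$ is continuous, so $r(I)$ is a single point.

The same argument applies to $a$. Since $N=1-2\rho$, the density of states is constant along both endpoints. Call its values $N_-$ and $N_+$. We have $N_-<N_+$, because $(a(s),b(s))\subset\Sigma(v_s)=\operatorname{supp}dN_{v_s}$.

*Step 5: continuation to all of $S$.* Fix one such pair $N_-<N_+$. Let $S_0$ be the set of $s$ for which $\mathcal U_s$ has a component whose endpoints have density of states $N_-$ and $N_+$. Such a component is unique, since $N$ is monotone. By Steps 1–4, $S_0$ is nonempty and open.

Let $S'\subset S$ be a compact interval. By uniform continuity of $N$, these components have length bounded below for $s\in S_0\cap S'$. So the neighborhoods (9) have a uniform radius, and $S_0\cap S'$ is closed. Thus $S_0$ is also closed in $S$, and $S_0=S$. Since $Z(v_s)$ is closed, the second alternative holds. ∎

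### Proof of Theorem 1

(a) By Theorem 2, it suffices to show that $Z(w+\lambda v)$ is empty for large $\lambda$. For $w=0$ this is the theorem of Sorets and Spencer [SS]. We recall the standard convexity proof, which allows any $w$.

Let $v,w$ be holomorphic near the strip $|\operatorname{Im}x|\le y_0$. For $\lambda\ge1$ and $E\in\Sigma(w+\lambda v)$, the ratio $E/\lambda$ lies in a fixed compact interval $I$. The zeros of $v-\xi$ are isolated for each $\xi$. By compactness there is $c>0$ such that each $\xi\in I$ has a height $y\in(0,y_0/2)$ with $|v-\xi|\ge c$ on the line $\operatorname{Im}x=y$.

Take $\xi=E/\lambda$ with $\lambda$ large. On that line $|E-w-\lambda v|\ge1+c\lambda/2$. The cocycle then preserves the cone $|u_1|\ge|u_2|$ and expands $|u_1|$ by at least $c\lambda/2$. So $L(E,y)\ge\log(c\lambda/2)$.

We also have $L(E,y_0)\le\log(C\lambda)$. Since $y\le y_0/2$, convexity gives $L(E,0)\ge\log\lambda-C'$, which is positive for large $\lambda$.

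(b) Suppose $Z(w+\lambda v)$ has empty interior. Since $L$ is continuous, any interval in the spectrum would contain a subinterval on which $L>0$. This contradicts (E). So the spectrum is compact, perfect and nowhere dense. ∎

**Corollary 10.** *Let $\alpha$ be irrational.*

*(i) If one member of an analytic family has Cantor spectrum, then so do the members at all but countably many parameters.*

*(ii) For each $d\ge1$, the real trigonometric polynomials of degree at most $d$ whose spectrum is not a Cantor set form a Lebesgue null and meagre subset of $\mathbb R^{2d+1}$.*

*Proof.* Part (i) follows from Theorem 2 and (E). The set in (ii) is the union, over intervals $J$ with rational endpoints, of the closed sets $\{v:J\subset\Sigma(v)\}$. By Theorem 1, each of these meets every line parallel to $\cos2\pi x$ in a countable set. By Fubini's theorem each is null, and hence nowhere dense. ∎

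## 8. Infinitely many exceptional couplings

We prove Theorem 3 by solving (2) with Newton's method, using the potential to cancel all resonant terms.

### Setup

Choose points $\zeta_j$ on the unit circle and distinct numbers $\delta_j\in(0,1)$, $j\ge1$, such that the discs $\{|\zeta-\zeta_j|<3\delta_j\}$ are pairwise disjoint and lie in $\{|\zeta+i|<\frac12\}$. The exceptional couplings will be $\lambda_j=\delta_j^2$. For $1\le r\le2$ put
$$\Omega_r=\bigcup_j\{|\zeta-\zeta_j|<r\delta_j\}.$$
In this section $\delta$ denotes the locally constant function equal to $\delta_j$ on the $j$-th disc.

For $F(\zeta,x)=\sum_kF_k(\zeta)e(kx)$, with each $F_k$ holomorphic on $\Omega_r$, put
$$\|F\|_r=\sum_ke^{r|k|}\sup_{\Omega_r}|F_k|,\qquad F^+(\zeta,x)=F(\zeta,x+\alpha),\qquad\langle F\rangle=F_0 .$$
The norm $\|\cdot\|_r$ is a Banach algebra norm.

Let $m_0(\zeta)=\zeta^{-1/2}$, with the branch fixed by $m_0(-i)=e^{i\pi/4}$. Then $\pi/6<\arg m_0<\pi/3$. Put $E(\zeta)=m_0+1/m_0$. We seek a small $P(\zeta,x)$ and a real $v(x)$, independent of $\zeta$, such that
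$$\Phi(P,v):=m^++\frac1m+\delta^2v-E=0,\qquad\text{where }m=m_0e^P. \tag{11}$$

Let $G$ be the solution of $G^+-G=P-\langle P\rangle$ with mean zero. Define
$$[P]_r=\|P/\delta\|_r+\|G\|_r+\sup_{\Omega_r}|\partial_\zeta\langle P\rangle| .$$
For $1\le r-d<r\le2$, the Diophantine condition and Cauchy's estimate give
$$[P]_{r-d}\le C(\gamma,\tau)\,d^{-\tau}\|P/\delta\|_r. \tag{12}$$

### The Newton step

**Lemma 11.** *There are absolute constants $\eta\in(0,\frac12)$ and $C$ with the following property. Let $1\le r-d<r\le2$. Suppose that*
$$[P]_r\le\eta,\qquad\varepsilon:=\|\Phi(P,v)/\delta^2\|_r\le\eta d.$$
*Then there are $Q(\zeta,x)$ and a real $u(x)$ such that*
$$\|u\|_r\le C\varepsilon,\qquad\|Q/\delta\|_{r-d}\le\frac{C\varepsilon}d,\qquad\|\Phi(P+Q,v+u)/\delta^2\|_{r-d}\le\frac{C\varepsilon^2}{d^2}.$$
*Moreover, the $k$-th Fourier coefficient of $u$ vanishes unless $e(k\alpha)$ is within $\frac12$ of $i$ or $-i$.*

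*Proof.* Write $\Phi=\Phi(P,v)$. Put $g=e^{-2G}$ and $\mu(\zeta)=\zeta e^{-2\langle P\rangle}$, so that
$$m^{-2}=\mu\,g^+/g.$$
For small $\eta$ we have
$$|\mu-\zeta|<\delta,\qquad|\mu'-1|\le\tfrac12,\qquad\|1/g^+-1\|_r\le\tfrac14 .$$
So $|\mu(\zeta)-\mu(\zeta')|\ge\frac12|\zeta-\zeta'|$ on each disc of $\Omega_r$. Different discs have disjoint images, all contained in $\{|\zeta+i|<\frac12\}$.

Let $\mathcal K=\{k:e(k\alpha)\in\mu(\Omega_r)\}$. For $k\in\mathcal K$, let $\xi_k\in\Omega_r$ be the unique solution of $\mu(\xi_k)=e(k\alpha)$. Since $\operatorname{Im}e(k\alpha)<0$ for $k\in\mathcal K$, the sets $\mathcal K$ and $-\mathcal K$ are disjoint. Put
$$u=\sum_{k\in\mathcal K}\big(c_ke(kx)+\bar c_ke(-kx)\big),\qquad F=\frac{\Phi/\delta^2+u}{g^+}.$$

We choose the $c_k$ so that $F_k(\xi_k)=0$ for all $k\in\mathcal K$. These equations read
$$c_k+\big(u\,(1/g^+-1)\big)_k(\xi_k)=-\big(\Phi/(\delta^2g^+)\big)_k(\xi_k).$$
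In the norm $\sum_{k\in\mathcal K}e^{r|k|}|c_k|$, the second term on the left is a real-linear operator of norm at most $\frac12$. So there is a solution, and it satisfies $\|u\|_r+\|F\|_r\le C\varepsilon$.

The functions $X_k=F_k/(\mu-e(k\alpha))$, $k\in\mathbb Z$, are now holomorphic on $\Omega_r$. Let $\zeta\in\Omega_{r-d}$. The inequality $|\mu-e(k\alpha)|\ge d\delta/8$ holds either at $\zeta$ or on the whole circle of radius $d\delta/2$ about $\zeta$. Using the maximum principle in the second case, we get
$$\delta\,|X_k(\zeta)|\le8d^{-1}\sup_{\Omega_r}|F_k|.$$
Thus $X=\sum_kX_ke(kx)$ satisfies $\|\delta X\|_{r-d}\le C\varepsilon/d$ and $X^+-\mu X=-F$.

Set $Q=\delta^2gX/m$. Then $\|Q/\delta\|_{r-d}\le C\varepsilon/d$, and
$$m^+Q^+-Q/m=\delta^2g^+(X^+-\mu X)=-\Phi-\delta^2u .$$
Therefore
$$\Phi(P+Q,v+u)=m^+\big(e^{Q^+}-1-Q^+\big)+m^{-1}\big(e^{-Q}-1+Q\big).$$
After division by $\delta^2$, this has norm at most $C\|Q/\delta\|_{r-d}^2$. ∎

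### Proof of Theorem 3

Choose $k_0\ge1$ with $\operatorname{Re}e(k_0\alpha)>\frac12$. Start from $P=0$ and $v=c\cos2\pi k_0x$, where $c>0$ is small. Then $\Phi/\delta^2=v$, so the initial error $\varepsilon_0=\|v\|_2$ is as small as we wish.

Apply Lemma 11 repeatedly with $r_n=1+2^{-n}$ and $d_n=2^{-n-2}$, so that $r_{n+1}=r_n-2d_n$. By the lemma and (12), the errors $\varepsilon_n$ and the corrections $Q^{(n)}$ satisfy
$$\varepsilon_{n+1}\le C4^n\varepsilon_n^2,\qquad[Q^{(n)}]_{r_{n+1}}\le Cd_n^{-\tau-1}\varepsilon_n .$$
For small $\varepsilon_0$, induction gives $\varepsilon_n\le\varepsilon_0\,2^{-(\tau+2)n}$. Hence the hypotheses $[P]_{r_n}\le\eta$ and $\varepsilon_n\le\eta d_n$ hold at every step, and the iteration converges in $\|\cdot\|_1$ to a solution of (11).

The limit $v$ is real, and it is analytic because its Fourier coefficients decay exponentially. It is nonconstant because its $k_0$-th coefficient is never changed. Since $|P|\le\eta<\pi/6$ for real $x$, the function $m$ takes values in $\mathbb H$.

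Finally, let $\zeta$ run over the arc of the unit circle in the $j$-th disc of $\Omega_1$. Then $E(\zeta)=2\cos(\arg m_0(\zeta))$ runs over a nondegenerate real interval. At each such energy, $m(\zeta,\cdot)$ solves (2) for the potential $\delta_j^2v$. By (3), this interval lies in $Z(\delta_j^2v)\subset\Sigma(\delta_j^2v)$. ∎

## References

[A10] A. Avila, *Almost reducibility and absolute continuity I*, arXiv:1006.0704.

[A15] A. Avila, *Global theory of one-frequency Schrödinger operators*, Acta Math. 215 (2015).

[A23] A. Avila, *KAM, Lyapunov exponents, and the spectral dichotomy for typical one-frequency Schrödinger operators*, arXiv:2308.11071.

[AFK] A. Avila, B. Fayad, R. Krikorian, *A KAM scheme for SL(2,R) cocycles with Liouvillean frequencies*, Geom. Funct. Anal. 21 (2011).

[AJ09] A. Avila, S. Jitomirskaya, *The Ten Martini Problem*, Ann. of Math. 170 (2009).

[AJ10] A. Avila, S. Jitomirskaya, *Almost localization and almost reducibility*, J. Eur. Math. Soc. 12 (2010).

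[BJ] J. Bourgain, S. Jitomirskaya, *Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential*, J. Stat. Phys. 108 (2002).

[CEY] M.-D. Choi, G. Elliott, N. Yui, *Gauss polynomials and the rotation algebra*, Invent. Math. 99 (1990).

[D] D. Damanik, *Schrödinger operators with dynamically defined potentials*, Ergodic Theory Dynam. Systems 37 (2017).

[E] L. H. Eliasson, *Floquet solutions for the 1-dimensional quasi-periodic Schrödinger equation*, Comm. Math. Phys. 146 (1992).

[Ge24] L. Ge, *On the almost reducibility conjecture*, Geom. Funct. Anal. 34 (2024).

[Ge26] L. Ge, *The Dry Ten Martini Problem for subcritical Type I operators*, arXiv:2609.37438.

[GJY1] L. Ge, S. Jitomirskaya, J. You, *The Robust Ten Martini Problem*, arXiv:2609.15812.

[GJY2] L. Ge, S. Jitomirskaya, J. You, *The Supercritical Ten Martini Problem*, arXiv:2611.13068.

[GS] M. Goldstein, W. Schlag, *On resonances and the formation of gaps in the spectrum of quasi-periodic Schrödinger equations*, Ann. of Math. 173 (2011).

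[H] R. Han, *Dry Ten Martini problem for the non-self-dual extended Harper's model*, Trans. Amer. Math. Soc. 370 (2018).

[HSY] R. Han, W. Schlag, F. Yang, *Cantor spectrum at a fixed Diophantine frequency*, arXiv:2611.31904.

[HY] X. Hou, J. You, *Almost reducibility and non-perturbative reducibility of quasi-periodic linear systems*, Invent. Math. 190 (2012).

[K] S. Kotani, *Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schrödinger operators*, in Stochastic Analysis, North-Holland, 1984.

[LXZ] X. Li, D. Xu, Q. Zhou, *Monotonicity, global symplectification and the stability of Dry Ten Martini Problem*, arXiv:2601.02222.

[MP] J. Moser, J. Pöschel, *An extension of a result by Dinaburg and Sinai on quasi-periodic potentials*, Comment. Math. Helv. 59 (1984).

[P04] J. Puig, *Cantor spectrum for the almost Mathieu operator*, Comm. Math. Phys. 244 (2004).

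[P06] J. Puig, *A nonperturbative Eliasson's reducibility theorem*, Nonlinearity 19 (2006).

[S] B. Simon, *Kotani theory for one dimensional stochastic Jacobi matrices*, Comm. Math. Phys. 89 (1983).

[SS] E. Sorets, T. Spencer, *Positive Lyapunov exponents for Schrödinger operators with quasi-periodic potentials*, Comm. Math. Phys. 142 (1991).

[YZ] J. You, Q. Zhou, *Embedding of analytic quasi-periodic cocycles into analytic quasi-periodic linear systems and its applications*, Comm. Math. Phys. 323 (2013).
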